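\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conj}[theorem]{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{corA}{Corollary A}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\inte}{int}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}

\begin{document}

\title[Dynamical spectra in arbitrary dimension]{Interior of the Markov and Lagrange Dynamical Spectra in Arbitrary Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

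\begin{abstract}
The Markov and Lagrange spectra of a typical surface horseshoe of Hausdorff dimension greater than one contain intervals. The known proof uses stable intersections of regular Cantor sets on the line and does not apply on manifolds of higher dimension.

We solve this problem in every dimension, with no conformality assumption. For a $C^r$-generic diffeomorphism with a horseshoe, $1\le r\le\infty$, and a prevalent smooth function, we compute the Hausdorff dimension of both spectra below any level. We show that they contain intervals as soon as the corresponding part of the horseshoe has dimension greater than one. If the weakest directions of the horseshoe are one-dimensional, each spectrum passes from dimension less than one to nonempty interior at a single point.

Stable intersections are replaced by a projection theorem: a prevalent $C^\infty$ map into $\R^m$ sends any given Borel set of Hausdorff dimension greater than $m$ onto a set with nonempty interior.
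\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The classical spectra and images of Cantor sets}

For an irrational number $\alpha$, put
$$k(\alpha)=\limsup_{q\to\infty}\frac{1}{q\,\operatorname{dist}(q\alpha,\mathbb Z)}.$$
The finite values of $k$ form the \textbf{Lagrange spectrum}. Let $\sigma$ be the shift on $\N^{\mathbb Z}$ and let
$$f((a_n))=[a_0;a_1,\dots]+[0;a_{-1},a_{-2},\dots].$$
By Perron's formula, the Lagrange spectrum consists of the finite values of $\limsup_{n\to\infty}f\circ\sigma^n$. The finite values of $\sup_{n\in\mathbb Z}f\circ\sigma^n$ form the \textbf{Markov spectrum}. Hall showed that both contain a half-line (see \cite{CF}), and Moreira \cite{M18} determined the Hausdorff dimension of their initial segments. Both proofs study the image of a product of Cantor sets under the map $(x,y)\mapsto x+y$.

Write $HD$ for Hausdorff dimension. If $E\subset\R^N$ is any Borel set with $HD(E)>m$, then almost every linear map to $\R^m$ sends $E$ onto a set of positive measure, by the Marstrand--Mattila theorem \cite{Mat}. Interior points are harder to obtain. Falconer and O'Neil \cite{FO} and Peres and Schlag \cite{PS} obtain them when $HD(E)>2m$. The hypothesis $HD(E)>m$ is not enough: the complement of the rational translates of a Besicovitch set has full area in the plane, and none of its linear projections contains an interval.

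At the threshold $m=1$, Moreira and Yoccoz \cite{MY01} find intervals for products of generic regular Cantor sets. The recent papers \cite{ARW,JS} prove absolute continuity for prescribed projections of several classes of dynamically defined measures. For general sets one may ask:

\smallskip
\textbf{Question 1.} If $HD(E)>m$, does a typical \emph{smooth} map to $\R^m$ send $E$ onto a set with nonempty interior?

\subsection{Dynamical spectra in higher dimension}

Let $M$ be a compact smooth manifold and $\varphi\in\Diff^r(M)$. A \textbf{horseshoe} $\Lambda$ is an infinite, transitive, locally maximal, totally disconnected hyperbolic set. A \textbf{subhorseshoe} is a transitive, locally maximal, compact invariant subset of $\Lambda$; it may be a periodic orbit. For a continuous $f:M\to\R$ put
$$m_f(x)=\sup_{n\in\mathbb Z}f(\varphi^n x),\qquad \ell_f(x)=\limsup_{n\to\infty}f(\varphi^n x).$$
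The \textbf{Markov} and \textbf{Lagrange spectra} of a compact invariant set $K$ are $M_f(K)=m_f(K)$ and $L_f(K)=\ell_f(K)$. We also put $\Lambda_t=\{x\in\Lambda:\ m_f(x)\le t\}$.

Suppose that $M$ is a surface and $HD(\Lambda)>1$. Moreira and Roma\~na \cite{MR} proved, using \cite{MY01,MY10}, that both spectra contain intervals for typical $\varphi$ and $f$. Lima and Moreira \cite{LM} found the point at which the intervals begin. The dimension of initial segments is studied in \cite{CMM,LMV,V}, and flows on three-manifolds are reduced to surface maps in \cite{MR2,Ro}. In higher dimension, intervals are known for certain height functions on noncompact spaces, where they come from deep cusp excursions \cite{PP,CWZ}. To our knowledge the following question has remained open.

\smallskip
\textbf{Question 2.} Let $\dim M\ge3$. Do the spectra of a typical horseshoe with $HD(\Lambda)>1$ contain intervals? What is the dimension of their initial segments?

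\smallskip
The surface proofs use that $\Lambda$ is locally a $C^1$ image of a product of two regular Cantor sets on the line. In higher dimension the holonomies are in general only H\"older, and $HD(\Lambda)$ need not even depend continuously on $\varphi$ \cite{BDV}.

We answer both questions. For functions, ``typical'' will mean prevalent \cite{HSY}. A subset of a complete metric linear space is \textbf{prevalent} if it contains a Borel set $\mathcal H$ for which some compactly supported random vector $g$ satisfies $\PP(f+g\in\mathcal H)=1$ for every $f$. Prevalent sets are dense, and countable intersections of prevalent sets are prevalent.

\begin{thmA}
Let $E\subset M$ be a Borel set with $HD(E)>m$, and let $1\le k\le\infty$. For a prevalent $f\in C^k(M,\R^m)$, the set $f(E)$ has nonempty interior.
\end{thmA}

The number $m$ cannot be lowered, since smooth maps do not increase dimension.

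Given a diffeomorphism, a horseshoe $\Lambda$ and a function $f$, define
\begin{align*}
\Delta_M(t)&=\sup_{s<t}HD(\Lambda_s),\\
\Delta_L(t)&=\sup\{HD(K):\ K\text{ is a subhorseshoe and }\max_Kf<t\},
\end{align*}
with $\sup\emptyset=0$. For $\psi$ near $\varphi$ we write $\Lambda_\psi$ for the continuation of $\Lambda$. The spectra, the sets $\Lambda_t$ and the numbers $\Delta_M,\Delta_L$ then refer to $(\psi,\Lambda_\psi,f)$.

\begin{thmB}
Let $\Lambda$ be a horseshoe of $\varphi\in\Diff^r(M)$, where $1\le r\le\infty$ and $M$ has any dimension. There are an open set $\mathcal U\ni\varphi$ and a residual set $\mathcal R\subset\mathcal U$ with the following property. For $\psi\in\mathcal R$ and $1\le k\le\infty$ there is a prevalent set $\mathcal H_\psi\subset C^k(M,\R)$ such that, for all $f\in\mathcal H_\psi$ and $t\in\R$,
\begin{align*}
HD\big(M_f(\Lambda_\psi)\cap(-\infty,t)\big)&=\min\{1,\Delta_M(t)\},\\
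HD\big(L_f(\Lambda_\psi)\cap(-\infty,t)\big)&=\min\{1,\Delta_L(t)\}.
\end{align*}
The first of these two sets has nonempty interior if $\Delta_M(t)>1$, and the second if $\Delta_L(t)>1$.
\end{thmB}

\begin{corA}
For $\psi\in\mathcal R$ and $f\in\mathcal H_\psi$, both spectra have Hausdorff dimension $\min\{1,HD(\Lambda_\psi)\}$. If $HD(\Lambda_\psi)>1$, both contain intervals.
\end{corA}

The case $r=1$ is beyond the method of stable intersections even on surfaces, because $C^1$-stable intersections of regular Cantor sets do not exist \cite{M11}.

We say that $\Lambda$ has \textbf{simple weak directions} if its hyperbolic splitting refines to a dominated splitting
$$E^{ss}\oplus E^{ws}\oplus E^{wu}\oplus E^{uu},\qquad \dim E^{ws}=\dim E^{wu}=1,$$
where $E^{ss}$ and $E^{uu}$ may be zero. This is an open condition.

\begin{thmC}
If $\Lambda$ has simple weak directions, then $\mathcal U$ and $\mathcal R$ in Theorem B can be chosen so that the following also holds. Let $\psi\in\mathcal R$ satisfy $HD(\Lambda_\psi)>1$, let $f\in\mathcal H_\psi$, and put
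$$a=\inf\{t:\Delta_M(t)>1\},\qquad \tilde a=\inf\{t:\Delta_L(t)>1\}.$$
Then, for every $\delta>0$,
\begin{align*}
HD\big(M_f(\Lambda_\psi)\cap(-\infty,a-\delta)\big)&<1,& \inte\big(M_f(\Lambda_\psi)\cap(a,a+\delta)\big)&\ne\emptyset,\\
HD\big(L_f(\Lambda_\psi)\cap(-\infty,\tilde a-\delta)\big)&<1,& \inte\big(L_f(\Lambda_\psi)\cap(\tilde a,\tilde a+\delta)\big)&\ne\emptyset.
\end{align*}
\end{thmC}

We do not prove Theorem C without the hypothesis on the weak directions. Nor do we claim that $\mathcal H_\psi$ is residual, as the corresponding set in \cite{LM} is.

The frame of the argument is due to Lima and Moreira \cite{LM}. Between $\Lambda_s$ and $\Lambda_{s'}$ there is a hyperbolic set of finite type. It splits into subhorseshoes and transient sets, and the Lagrange spectrum sees only the former. There are countably many such sets, so generic properties can be imposed on all of them at once. In particular, one can try to make them all avoid dimension one.

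Two ingredients must be added. The first is Theorem A. Its proof combines Kaufman's energy estimate, independent perturbations at an intermediate scale as in \cite{MY01}, and a martingale of densities in the manner of Shmerkin and Suomala \cite{SS}. Random smooth images were used by Ekstr\"om \cite{E} to study Fourier dimension.

The second is a generic lower bound for dimension. Moreira, Palis and Viana \cite{MPV} announced the plan of measuring a horseshoe by its weakest rates and then perturbing to extract a subhorseshoe without strong connections; see also \cite{MS}. We prove the version that we need, using dominated subsystems as in \cite{CPZ} and independent translations as in \cite{JPS}.

\subsection{Organization of the article}

Section 2 proves Theorem A. Section 3 studies the dimension of hyperbolic sets of finite type. Section 4 finds images of large sets inside the spectra. Theorem B is proved in Section 5 and Theorem C in Section 6. The letters $C$ and $c$ denote positive constants that may change from line to line.

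\section{Interior of smooth images of fractal sets}

Embed $M$ smoothly in $\R^N$, and give $\R^m$ the maximum norm. Let $T$ be a random $m\times N$ matrix with independent entries, uniform in $[-1,1]$. Let $z\ne0$ and $y\in\R^m$. Conditioning on all the columns except the one that multiplies the largest coordinate of $z$, we get
\begin{equation}\label{small}
\PP(|Tz+y|\le\varepsilon)\le C(\varepsilon/|z|)^m.
\end{equation}
We first record two known consequences of linear perturbation (cf. \cite{HK}).

\begin{lemma}\label{linear}
Let $K\subset M$ be compact and nonempty. A prevalent $f\in C^k(M,\R)$ has a unique maximum point on $K$ and satisfies $HD(f(K))=\min\{1,HD(K)\}$.
\end{lemma}

\begin{proof}
Take $m=1$. The function $T\mapsto\max_K(f+T)$ is convex, and every maximum point is a subgradient of it. It is differentiable almost everywhere, so the maximum point is almost surely unique. Uniqueness is a $G_\delta$ condition on $f$.

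Let $0<s<\min\{1,HD(K)\}$, and let $\mu$ be a probability on $K$ with finite $s$-energy. By \eqref{small},
$$\EE\,|(f+T)(x)-(f+T)(x')|^{-s}\le C|x-x'|^{-s}.$$
So $(f+T)_*\mu$ almost surely has finite $s$-energy, which is an $F_\sigma$ condition. Intersecting over rational $s$ gives the lower bound. The upper bound holds because $f$ is Lipschitz.
\end{proof}

Now let $E$ be as in Theorem A. By Frostman's lemma there are $\kappa>0$ and a probability $\mu$, with compact support in $E$, such that $\mu(B(x,\rho))\le C\rho^{m+\kappa}$. Hence
\begin{equation}\label{energy}
\int_{|x'-x|\le\rho}|x-x'|^{-m}\,d\mu(x')\le C\rho^{\kappa}.
\end{equation}
For $i\ge1$ put $\rho_i=i^{-12/\kappa}$ and $\delta_i=\rho_i/(8Ni^2)$.

\begin{lemma}\label{cells}
There are a compact set $K\subset E$ with $\mu(K)>0$ and finite partitions $\mathcal Q_i$ of $K$, each refining the previous one, whose cells have diameter at most $\sqrt N\rho_i$ and mutual distance at least $2\delta_i$.
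\end{lemma}

\begin{proof}
Consider a grid of cubes of side $\rho_i$ and the open $\delta_i$-neighbourhood of its walls. The average of the $\mu$-measure of this neighbourhood over translations of the grid is at most $2N\delta_i/\rho_i=1/(4i^2)$. For each $i$ choose a translation that does no worse than this bound, and remove the neighbourhood from the support of $\mu$. The remaining set $K$ has measure at least $1/2$. Let $\mathcal Q_i$ be the partition of $K$ by the first $i$ grids.
\end{proof}

\begin{proof}[Proof of Theorem A]
For $Q\in\mathcal Q_i$ choose a smooth function $\zeta_{i,Q}$ that equals $1$ on $Q$, is supported in the open $\delta_i$-neighbourhood of $Q$, and satisfies $\|\zeta_{i,Q}\|_{C^l}\le C_l\delta_i^{-l}$ for all $l$. Let $\xi_{i,Q}$ be uniform in $[-1,1]^m$, independent of each other and of $T$. Put
$$g(x)=Tx+\sum_{i\ge1}2^{-i}\sum_{Q\in\mathcal Q_i}\xi_{i,Q}\,\zeta_{i,Q}(x).$$
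For each $i$ the supports are disjoint, and $\delta_i^{-1}$ grows polynomially in $i$. So the series converges in every $C^l$, uniformly in the coefficients, and the law of $g$ has compact support in $C^k(M,\R^m)$.

The set of maps $F$ for which $F(K)$ contains a closed ball with rational centre and positive rational radius is an $F_\sigma$ set. It therefore suffices to fix $f$ and to show that $F=f+g$ almost surely has $\inte F(K)\ne\emptyset$.

\emph{Step 1: no cell is heavy.} Put $F_0=f+T$. Let $Q_i(x)$ be the cell of $\mathcal Q_i$ that contains $x\in K$, and let
$$H_i(x)=\mu\{x'\in Q_i(x):\ |F_0(x')-F_0(x)|\le2^{1-i}\}.$$
By \eqref{small} and \eqref{energy}, $\EE H_i(x)\le C2^{-im}i^{-12}$. So the set $B_i=\{x\in K: H_i(x)>2^{-im}i^{-6}\}$ satisfies $\EE\,\mu(B_i)\le Ci^{-6}$, and almost surely $\sum_i\mu(B_i)<\infty$.

Fix such a $T$. Choose $i_0$ so that the restriction $\nu$ of $\mu$ to $K\setminus\bigcup_{i\ge i_0}B_i$ is nonzero. By the triangle inequality,
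\begin{equation}\label{light}
\nu\{x\in Q:\ |F_0(x)-y|\le2^{-i}\}\le2^{-im}i^{-6}
\end{equation}
for all $i\ge i_0$, $Q\in\mathcal Q_i$ and $y\in\R^m$. The measure $\nu$ does not depend on the $\xi_{i,Q}$.

\emph{Step 2: a martingale of densities.} Let $\xi_1,\xi_2,\dots$ be independent and uniform in $[-1,1]^m$, and let $\theta$ be the density of $\sum_{j\ge1}2^{-j}\xi_j$. It is supported in $[-1,1]^m$. It is Lipschitz, because the density of the sum of the first two terms already is. The function $\theta_i(y)=2^{im}\theta(2^iy)$ is the density of $\sum_{j>i}2^{-j}\xi_j$, so
\begin{equation}\label{mart}
\EE\,\theta_i(y-2^{-i}\xi_i)=\theta_{i-1}(y).
\end{equation}
On $K$ put $F_i(x)=F_0(x)+\sum_{j\le i}2^{-j}\xi_{j,Q_j(x)}$. Then $F_i\to F$ uniformly on $K$. Define
$$p_i(y)=\int\theta_i(y-F_i(x))\,d\nu(x)=\sum_{Q\in\mathcal Q_i}X_Q,\qquad X_Q=\int_Q\theta_i(y-F_i(x))\,d\nu(x).$$

Fix $y$ and $i>i_0$, and condition on the coefficients of levels less than $i$. The variables $X_Q$ are then independent, and by \eqref{mart} their sum has mean $p:=p_{i-1}(y)$. Since the partitions are nested, $F_i-F_0$ is constant on each $Q\in\mathcal Q_i$. Hence \eqref{light} gives
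$$0\le X_Q\le b_i:=\|\theta\|_\infty\, i^{-6}.$$
The sum of the variances is at most $b_ip$. Bernstein's inequality, with $u=i^{-2}(1+p)$, gives
\begin{equation}\label{bern}
\PP\big(|p_i(y)-p|\ge u\big)\le2\exp\Big(-\frac{u^2}{2b_i(p+u/3)}\Big)\le2e^{-ci^2}.
\end{equation}

\emph{Step 3: uniform convergence.} All the $p_i$ vanish outside one fixed cube, and $p_i$ has Lipschitz constant at most $C2^{(m+1)i}$. Apply \eqref{bern} at the points of a net of mesh $2^{-(m+2)i}$ in that cube. The net has at most $C2^{m(m+2)i}$ points. By the Borel--Cantelli lemma, almost surely, for all large $i$,
$$\|p_i-p_{i-1}\|_\infty\le i^{-2}(1+\|p_{i-1}\|_\infty)+C2^{-i}.$$
This inequality shows first that $\|p_i\|_\infty$ is bounded, and then that $p_i$ converges uniformly to a continuous function $p_\infty$. The measures $p_i(y)\,dy$ converge weakly to $F_*\nu$. Thus $p_\infty$ is the density of $F_*\nu$, and the nonempty open set $\{p_\infty>0\}$ is contained in the compact set $F(K)$.
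\end{proof}

\section{Fractal geometry of horseshoes in arbitrary dimension}

Fix $\varphi$ and $\Lambda$. There are an irreducible one-step subshift of finite type $(\Sigma,\sigma)$, a neighbourhood $\mathcal U$ of $\varphi$, and conjugacies $\pi_\psi:\Sigma\to\Lambda_\psi$ for $\psi\in\mathcal U$. We write $Y_\psi=\pi_\psi(Y)$, and we drop the index of $\pi$ when it is clear. The \emph{past} of a sequence is its restriction to negative times, and its \emph{future} is the rest.

Since $\Lambda$ is totally disconnected, it has a neighbourhood that is a finite disjoint union of chart domains. We regard this neighbourhood as an open subset of $\R^{\dim M}$. After shrinking $\mathcal U$, there are constants $C$ and $0<\alpha<\beta$ for which the following standard facts hold throughout $\mathcal U$ (see \cite{KH}).

\begin{enumerate}
\item[(H1)] If $\omega,\omega'$ agree on $[-n,n]$, then $|\pi\omega-\pi\omega'|\le Ce^{-\alpha n}$. If they do not, then $|\pi\omega-\pi\omega'|\ge C^{-1}e^{-\beta n}$. All Lyapunov exponents on $\Lambda_\psi$ have modulus greater than $2\alpha$.
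\item[(H2)] If $\omega_0=\omega_0'$, and $\omega''$ has the past of $\omega$ and the future of $\omega'$, then
$$|\pi\omega-\pi\omega''|+|\pi\omega''-\pi\omega'|\le C|\pi\omega-\pi\omega'|.$$
\item[(H3)] $|\pi_{\psi'}\omega-\pi_\psi\omega|\le C\max_{\Lambda_\psi}|\psi'-\psi|$.
\end{enumerate}
Property (H2) is the uniform transversality of local stable and unstable manifolds. It requires no regularity of the holonomies. Property (H3) is Lipschitz shadowing.

\subsection{Hyperbolic sets of finite type}

A subshift $Y\subset\Sigma$ is of \textbf{finite type} if it is defined by forbidding finitely many words. There are countably many such sets. Each is the set of two-sided paths in a finite directed graph, whose vertices are words of a fixed length.

The strongly connected parts of the graph that contain a cycle give the \textbf{components} of $Y$. These are irreducible sets of finite type. The irreducible sets of finite type correspond exactly to the subhorseshoes, and we call them by that name too. A subhorseshoe is \textbf{trivial} if it is finite. We write $Y_1\to Y_2$ if some path leads from the component $Y_1$ to the component $Y_2$; in particular $Y_1\to Y_1$. Every sequence of $Y$ has its remote past in some $Y_1$ and its remote future in some $Y_2$, with $Y_1\to Y_2$.

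The next lemma is the observation of \cite{LM} on which everything rests.

\begin{lemma}\label{sandwich}
Let $\psi\in\mathcal U$, let $f$ be continuous and let $s<s'$. There is a set of finite type $Y$, with components $Y_i$, such that $\Lambda_s\subset Y_\psi\subset\Lambda_{s'}$ and
$$M_f(\Lambda_\psi)\cap(-\infty,s]\subset f(Y_\psi),\qquad L_f(\Lambda_\psi)\cap(-\infty,s]\subset\bigcup_if((Y_i)_\psi).$$
\end{lemma}

\begin{proof}
Choose $n$ so that $f\circ\pi$ oscillates by less than $s'-s$ on each cylinder based on $[-n,n]$. Allow exactly the words whose cylinder meets $\{f\circ\pi\le s\}$. The resulting $Y$ satisfies $\Lambda_s\subset Y_\psi\subset\Lambda_{s'}$.

If $m_f(x)\le s$, then $m_f(x)$ is a value of $f$ on the orbit closure of $x$, which lies in $\Lambda_s$. If $\ell_f(x)\le s$, then $f\le s$ on the forward limit set of $x$, and $\ell_f(x)$ is a value of $f$ on that set. All sufficiently late words of $x$ are then allowed. So its itinerary is eventually a path in a single component, and this component contains the limit set.
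\end{proof}

\subsection{The upper dimension}

For an ergodic measure $\mu$ on $\Sigma$, let $h(\mu)$ be its entropy. Let $\chi^u(\mu)$ be the least positive Lyapunov exponent of $\pi_*\mu$ for $\psi$, and let $\chi^s(\mu)$ be the least positive one for $\psi^{-1}$. For a subhorseshoe $Y$ put
$$d^u(Y,\psi)=\sup_\mu\frac{h(\mu)}{\chi^u(\mu)},\qquad d^s(Y,\psi)=\sup_\mu\frac{h(\mu)}{\chi^s(\mu)},$$
where $\mu$ runs over the ergodic measures on $Y$. Both numbers vanish if $Y$ is trivial, and both are positive otherwise. For a nonempty set of finite type $Y$, the \textbf{upper dimension} is
$$D(Y,\psi)=\max_{Y_1\to Y_2}\big(d^s(Y_1,\psi)+d^u(Y_2,\psi)\big).$$

\begin{lemma}\label{upper}
The functions $d^u$ and $d^s$ are upper semicontinuous in $\psi$, and $HD(Y_\psi)\le D(Y,\psi)$.
\end{lemma}

\begin{proof}
Let $Y_2$ be a subhorseshoe and let $s>d^u(Y_2,\psi)$. The functions
$$J_n(\omega)=\|(D\psi^n|E^u_{\pi\omega})^{-1}\|$$
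are continuous and submultiplicative. The subadditive variational principle \cite{CFH} states that
\begin{equation}\label{vp}
\lim_{n\to\infty}\frac1n\log\sum_{w}\max_{[w]\cap Y_2}J_n^s=\sup_\mu\big(h(\mu)-s\chi^u(\mu)\big).
\end{equation}
Here $w$ runs over the words of length $n$ of $Y_2$, and $\mu$ over its ergodic measures. The right side is negative, since $\chi^u>2\alpha$. So for some $n$ there are numbers $\theta_w$ with
$$\theta_w>\max_{[w]\cap Y_2}J_n,\qquad\sum_w\theta_w^s<1.$$
These inequalities persist under $C^1$ perturbations of $\psi$. By submultiplicativity and \eqref{vp}, they imply $d^u\le s$. This proves the semicontinuity of $d^u$, and the case of $d^s$ is symmetric.

The set $Y$ is a countable union of sets $G$ of the following form: the sequences that have a given central word, lie in $Y_1$ before it and lie in $Y_2$ after it. Suppose that $\omega,\omega'\in G$ have the same past, and that in both the central word is followed by the same words $w_1,\dots,w_j$ of length $n$. Let $d_i$ be the difference of the two orbits at the beginning of $w_i$.

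Except for boundedly many $i$ near $1$ and near $j$, the orbits at that time are as close as we like to $\pi([w_i]\cap Y_2)$, and $d_{i+1}$ is short and almost tangent to $E^u$. For these $i$ we have $|d_i|\le\theta_{w_i}|d_{i+1}|$. Therefore
$$|\pi\omega-\pi\omega'|\le C\theta_{w_1}\cdots\theta_{w_j}.$$
Stop each future when this product first falls below $\rho$. Since $\sum_w\theta_w^s<1$, there are at most $C\rho^{-s}$ stopped futures. In the same way, for $s'>d^s(Y_1,\psi)$, there are at most $C\rho^{-s'}$ stopped pasts.

Two sequences of $G$ with the same stopped past and the same stopped future have images within $C\rho$ of each other: compare both with the sequence that has the past of one and the future of the other. Hence $HD(\pi G)\le s+s'$.
\end{proof}

\subsection{Separated codes}

The bound in Lemma \ref{upper} can be strict, because points of $\Lambda_\psi$ may lie on the same strong unstable manifold. We shall avoid this on large subsystems.

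\begin{definition}
A \textbf{code} in $Y$ is a set $W$ of at least two words of the same length, all of whose two-sided concatenations lie in $Y$. We write $\overline W$ for the subshift formed by these concatenations and their shifts.

The code is \textbf{$u$-separated with exponent $q$} for $\psi$ if there is $c>0$ such that
$$|\pi_\psi\omega-\pi_\psi\omega'|\ge c\,(\#W)^{-j/q}$$
whenever $\omega,\omega'\in\Sigma$ have the same past and have futures in $W^{\N}$ that first differ in the $j$-th word. Reversing time defines \textbf{$s$-separated} codes.

A \textbf{test set} is a set $\pi_\psi(W_1^{-\N}\,v\,W_2^{\N})$. Here $W_1,W_2$ are codes, and $v$ is a nonempty word, placed at any position, such that all these sequences lie in $\Sigma$.
\end{definition}

For each $\psi$ there are countably many test sets, and they are compact.

\begin{lemma}\label{test}
\begin{enumerate}
\item[(a)] If $W_1$ is $s$-separated with exponent $q_1$ and $W_2$ is $u$-separated with exponent $q_2$, then every test set built from them has Hausdorff dimension at least $q_1+q_2$.
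\item[(b)] Let $W$ be separated with exponent $q$, let $0<q'<q$ and let $\omega^*\in\Sigma$. There is a code $W'$, separated in the same sense with exponent $q'$, such that $\overline{W'}\subset\overline W\setminus\{\omega^*\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Since $\psi$ is bi-Lipschitz, we may assume that $v$ covers time $0$. Choose the words on both sides of $v$ independently and uniformly. Suppose that two points of the test set are within $\rho$ of each other. By (H2), the point with the past of one and the future of the other is within $C\rho$ of both. So the indices $j_1,j_2$ of the first differing words in the past and in the future satisfy $(\#W_i)^{-j_i}\le C\rho^{q_i}$. Balls of radius $\rho$ thus have measure at most $C\rho^{q_1+q_2}$, and the mass distribution principle applies.

(b) Let $n$ be the length of the words of $W$. From $W^l$ delete the words of length $ln$ that start in $\omega^*$ at the times $0,\dots,ln-1$. The remaining code $W'$ satisfies $\omega^*\notin\overline{W'}$ and $\#W'\ge(\#W)^l-ln$. For large $l$ we have $(\#W')^{1/q'}\ge(\#W)^{l/q}$, which gives the exponent $q'$.
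\end{proof}

We use the following form of Katok's approximation theorem.

\begin{theorem}[{\cite[Theorem 3.3]{ACW}}]\label{katok}
Let $\psi$ be a $C^2$ diffeomorphism, and let $\mu$ be an ergodic hyperbolic measure of positive entropy with distinct Lyapunov exponents $\chi_1<\dots<\chi_l$. For each $\delta>0$ there is a horseshoe within distance $\delta$ of the support of $\mu$, with entropy greater than $h(\mu)-\delta$, that carries a dominated splitting $E_1\oplus\dots\oplus E_l$. The dimension of $E_i$ is the multiplicity of $\chi_i$, and for some $n\ge1$ all unit vectors $v\in E_i$ satisfy
$$e^{(\chi_i-\delta)n}\le|D\psi^nv|\le e^{(\chi_i+\delta)n}.$$
\end{theorem}

\begin{proposition}\label{sep}
Let $\psi\in\mathcal U$ be $C^\infty$, let $Y$ be a subhorseshoe, and let $0<q<\min\{1,d^u(Y,\psi)\}$. Every $C^r$-neighbourhood of $\psi$ contains a nonempty open set of maps for which $Y$ has a $u$-separated code with exponent $q$.
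\end{proposition}

\begin{proof}
We may assume that $r$ is finite.

\emph{Step 1: a dominated subhorseshoe.} Choose an ergodic measure $\mu$ on $Y$ with $h(\mu)>q\chi$, where $\chi=\chi^u(\mu)$. Choose $h$ with
$$q\chi<h<\min\{\chi,h(\mu)\}.$$
Let $\chi'$ be the next Lyapunov exponent above $\chi$, or $2\chi$ if there is none. Choose an integer $K$ with $K(\chi'-\chi)>2\chi$, and then $0<\delta<\alpha$ such that
\begin{equation}\label{delta}
(3K+2)\delta<\chi-h,\qquad K(\chi'-\delta)>(K+1)\chi,\qquad q(\chi+\delta)<h.
\end{equation}

Apply Theorem \ref{katok} with a number much smaller than $\delta$. Since $Y_\psi$ is locally maximal, we obtain a subhorseshoe $Z\subset Y$ with entropy $h_Z>h$ and a dominated splitting $E^s\oplus E^c\oplus F$. The three bundles correspond to the negative exponents, to $\chi$, and to the larger exponents.

Dominated splittings persist, so there is $\eta>0$ with the following property. Let $(z_j)$ be an orbit in $Z_\psi$, and let $A_j$ be matrices with $\|A_j-D\psi(z_j)\|<\eta$. Then $(A_j)$ preserves a splitting $E^s_j\oplus E^c_j\oplus F_j$, which is as close as we like to the original one if $\eta$ is small. Moreover, every product $A$ of $l$ consecutive matrices satisfies, for unit vectors $v$,
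\begin{equation}\label{rates}
\begin{aligned}
|Av|&\le Ce^{-\alpha l}&&(v\in E^s_j),\\
C^{-1}e^{(\chi-\delta)l}\le|Av|&\le Ce^{(\chi+\delta)l}&&(v\in E^c_j),\\
|Av|&\ge C^{-1}e^{(\chi'-\delta)l}&&(v\in F_j).
\end{aligned}
\end{equation}

We apply this as follows. Let $\psi'$ lie in a small fixed $C^1$-neighbourhood $\mathcal V$ of $\psi$. Suppose that two sequences of $\Sigma$ agree with one sequence of $Z$ on an interval of times, and remove a fixed number of times from each finite end of the interval. On what remains, the difference of the two $\psi'$-orbits satisfies $d_{j+1}=A_jd_j$. Here $A_j$ is the mean of $D\psi'$ on the segment joining the two points, and it is $\eta$-close to $D\psi(z_j)$. At the other times put $A_j=D\psi(z_j)$. By \eqref{rates}, going back $l$ steps within the interval has these effects:
\begin{enumerate}
\item[(i)] the norm of the $(E^s\oplus E^c)$-component of $d_j$ is multiplied by at least $C^{-1}e^{-(\chi+\delta)l}$;
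\item[(ii)] the norm of the $F$-component is multiplied by at most $Ce^{-(\chi'-\delta)l}$;
\item[(iii)] if the interval is unbounded on the left, then $d_j$ has no $E^s$-component, because it is bounded; so $|d_j|$ is multiplied by at most $Ce^{-(\chi-\delta)l}$.
\end{enumerate}

Now choose positive integers $p$, $g=Kp$, $b>p+g$ and $n>2b$, in this order, such that
\begin{gather}
p\big(\chi-h-(3K+2)\delta\big)>h+\chi+\delta+(r+1)\beta,\label{cp}\\
\alpha(b-g)>\chi(g+p),\label{cb}\\
\alpha(n-g-1)>(\chi+\delta)(g+1),\qquad(n-2b)h>qn(\chi+\delta).\label{cn}
\end{gather}
The last parameter is a large multiple $\ell$ of the period of $Z$. The constants $C$ below do not depend on $\ell$.

\emph{Step 2: blocks.} The loops of length $\ell$ at a fixed vertex of the graph of $Z$ give a code with at least $C^{-1}e^{h_Z\ell}$ words. Put $l_0=\lceil\sqrt\ell\,\rceil$. At most $C\ell e^{h_Z(\ell-l_0)}$ of these words contain a second occurrence of their own first $l_0$ letters, since the letters of that occurrence are determined by the earlier ones. Discard these words. Among the others, keep those that have the most frequent beginning of length $l_0$. At least $e^{h_Z\ell-C\sqrt\ell}$ words remain.

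In a concatenation of remaining words, a remaining word can occur only at a multiple of $\ell$. Indeed, any other occurrence would overlap one of the concatenated words in at least $\ell/2\ge l_0$ letters. The common beginning would then occur a second time in one of the two words.

Choose disjoint sets $V_1,\dots,V_n$ of remaining words, each of cardinality $S=\lceil e^{h\ell}\rceil$, and fix a \emph{default} word in each. A \emph{block} is a word $w=v_1\cdots v_n$, with $v_i\in V_i$, in which $v_i$ is the default word for $i\le b$ and for $i>n-b$. There are $S^{n-2b}$ blocks.

\emph{Step 3: the perturbations.} For $v\in\bigcup_iV_i$, let $Q_v\subset\Lambda_\psi$ be the set of points whose sequence contains $v$ starting at time $-\lfloor\ell/2\rfloor$. By (H1), the diameter of $Q_v$ tends to zero as $\ell\to\infty$, and $Q_v$ is at distance at least $\rho=C^{-1}e^{-\beta\ell}$ from the rest of $\Lambda_\psi$.

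Choose a smooth function $\zeta_v$ that equals $1$ on the $\rho/4$-neighbourhood of $Q_v$, is supported in its open $\rho/2$-neighbourhood, and satisfies $\|\zeta_v\|_{C^r}\le C\rho^{-r}$. Choose a unit vector $e_v\in E^c$ at a point of $\psi(Q_v\cap Z_\psi)$. Put
$$\psi_\tau=\psi+\sum_v\tau_v\zeta_ve_v,$$
where the $\tau_v$ are independent and uniform in $[-\tau_*,\tau_*]$, with $\tau_*=e^{-(r+1)\beta\ell}$. Then $\psi_\tau\to\psi$ in $C^r$ as $\ell\to\infty$, uniformly in $\tau$. By (H3), $|\pi_{\psi_\tau}\omega-\pi_\psi\omega|\le C\tau_*<\rho/4$. Hence $\zeta_v(\pi_{\psi_\tau}\omega)$ equals $1$ if $\pi_\psi\omega\in Q_v$, and equals $0$ otherwise.

Suppose that $\tau$ and $\tau'$ differ only in the coordinate $v$, and let $\omega\in Z$. The difference $d_j$ of the $\psi_\tau$-orbit and the $\psi_{\tau'}$-orbit with itinerary $\omega$ satisfies
$$d_{j+1}=A_jd_j+u_j,$$
with $A_j$ as in Step 1. Here $u_j=(\tau_v-\tau_v')e_v$ if $\pi_\psi\sigma^j\omega\in Q_v$, and $u_j=0$ otherwise. Let $\Pi^s_j$ and $\Pi^u_j$ be the projections onto $E^s_j$ and $E^c_j\oplus F_j$. The unique bounded solution is
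\begin{equation}\label{green}
d_t=\sum_{j<t}A_{t-1}\cdots A_{j+1}\Pi^s_{j+1}u_j-\sum_{j\ge t}(A_j\cdots A_t)^{-1}\Pi^u_{j+1}u_j.
\end{equation}
By \eqref{rates}, the term of index $j$ has norm at most $Ce^{-\alpha|j-t|}|u_j|$. Also, the $E^c_{j+1}$-component of $u_j$ has norm at least $|u_j|/2$. So for $j\ge t$ that term has norm at least $C^{-1}e^{-(\chi+\delta)(j+1-t)}|u_j|$.

\emph{Step 4: collisions are rare.} Let $w=v_1\cdots v_n$ be a block and let $b<i\le n-b$. Let $\omega(w,i)\in Z$ be the sequence that contains $v_1\cdots v_{i+p}$ starting at time $0$, and that consists of the default words, in cyclic order, everywhere else. Put
$$t_i=(i-1-g)\ell,\qquad P_i(w,\psi')=\pi_{\psi'}\sigma^{t_i}\omega(w,i),\qquad\varepsilon=e^{-(\chi-2\delta)(g+p)\ell}.$$
Two blocks $w,w'$ that first differ in the $i$-th word \emph{collide} for $\psi'$ if
$$|P_i(w,\psi')-P_i(w',\psi')|\le\varepsilon.$$

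Fix such a pair, and vary only $\tau_v$, where $v=v_i$. The orbit of $\omega(w,i)$ visits $Q_v$ at the time $j_0=(i-1)\ell+\lfloor\ell/2\rfloor$, and the orbit of $\omega(w',i)$ does not. By Step 2, every other visit of either orbit takes place at a time $j\equiv j_0\pmod{n\ell}$, and such a time satisfies $|j-t_i|\ge(n-g-1)\ell$. By \eqref{green}, changing $\tau_v$ to $\tau_v'$ therefore moves the vector $P_i(w,\psi_\tau)-P_i(w',\psi_\tau)$ by at least
$$\big(C^{-1}e^{-(\chi+\delta)(g+1)\ell}-Ce^{-\alpha(n-g-1)\ell}\big)\,|\tau_v-\tau_v'|.$$
By \eqref{cn}, the second term in the bracket is negligible for large $\ell$. So the probability that $w$ and $w'$ collide is at most $C\varepsilon\,e^{(\chi+\delta)(g+1)\ell}/\tau_*$.

For given $w$ and $i$ there are at most $S^{p+1}$ possible sequences $\omega(w',i)$. Hence the probability that $w$ collides with some block is at most $Ce^{\gamma\ell}$, where
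\begin{align*}
\gamma&=h(p+1)-(\chi-2\delta)(g+p)+(\chi+\delta)(g+1)+(r+1)\beta\\
&=-p\big(\chi-h-(3K+2)\delta\big)+h+\chi+\delta+(r+1)\beta.
\end{align*}
By \eqref{cp}, $\gamma<0$. For large $\ell$ we can therefore fix $\tau$ so that the set $W$ of blocks that collide with no other block satisfies
\begin{equation}\label{count}
\#W\ge\tfrac12S^{n-2b}\ge e^{q(\chi+\delta)n\ell}.
\end{equation}
The second inequality follows from \eqref{cn}. The maps $\psi'\in\mathcal V$ for which no two blocks of $W$ collide form an open set that contains $\psi_\tau$.

\emph{Step 5: separation.} Let $\psi'$ be such a map. Let $\omega,\omega'\in\Sigma$ have the same past, and futures in $W^{\N}$ that first differ in the $j$-th block. Call these blocks $w$ and $w'$, and suppose that they first differ in the $i$-th word. Let $x,x'$ be the points of the two $\psi'$-orbits $t_i$ steps after the beginning of the $j$-th block.

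We compare $x$ with $P_i(w,\psi')$. Shift $\omega$ so that $w$ begins at time $0$, and then replace its past by that of $\omega(w,i)$. By (H1), this moves $x$ by at most $Ce^{-\alpha(b-g)\ell}$. The new sequence lies in $Z$ and agrees with $\omega(w,i)$ at all times before $(i+p)\ell$. By (iii), the new point is within $Ce^{-(\chi-\delta)(g+p+1)\ell}$ of $P_i(w,\psi')$. By \eqref{cb} and the definition of $\varepsilon$, both errors are less than $\varepsilon/8$ for large $\ell$. The same holds for $x'$, and therefore
$$|x-x'|\ge\varepsilon/2.$$

The two itineraries agree for at least $g\ell$ further steps. By (ii), the $F$-component of $x-x'$ has norm at most $Ce^{-(\chi'-\delta)g\ell}$. This is less than $\varepsilon/4$ for large $\ell$, since $(\chi'-\delta)g>\chi(g+p)$ by \eqref{delta}. So the $(E^s\oplus E^c)$-component has norm at least $\varepsilon/4$.

Now go back to the beginning of the first block, using (i), and using the Lipschitz continuity of $\psi'$ for the last few steps. With \eqref{count}, this gives
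$$|\pi_{\psi'}\omega-\pi_{\psi'}\omega'|\ge C^{-1}\varepsilon\,e^{-(\chi+\delta)n\ell j}\ge C^{-1}\varepsilon\,(\#W)^{-j/q}.$$
Thus $W$ is $u$-separated with exponent $q$ for $\psi'$.
\end{proof}

\begin{corollary}\label{residual}
There is a residual set $\mathcal R\subset\mathcal U$ such that, for $\psi\in\mathcal R$, every nontrivial subhorseshoe $Y$ has a $u$-separated code with any given positive exponent less than $\min\{1,d^u(Y,\psi)\}$, and an $s$-separated code with any given positive exponent less than $\min\{1,d^s(Y,\psi)\}$.
\end{corollary}

\begin{proof}
Fix $Y$ and rationals $0<q<q'\le1$. Consider the union of $\{\psi:\ d^u(Y,\psi)<q'\}$ with the interior of the set of maps for which $Y$ has a $u$-separated code with exponent $q$. This union is open by Lemma \ref{upper}. It is dense by Proposition \ref{sep} and the density of $C^\infty$ diffeomorphisms. Intersect these countably many sets with the corresponding sets for $\psi^{-1}$.
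\end{proof}

\section{The Markov and Lagrange spectra of sets of finite type}

Fix $\psi\in\mathcal R$ and $1\le k\le\infty$. Let $\mathcal H_\psi$ be the set of $f\in C^k(M,\R)$ such that
\begin{enumerate}
\item[(1)] $f$ has a unique maximum point on $Y_\psi$ for every nonempty $Y$ of finite type;
\item[(2)] $HD(f(E))=\min\{1,HD(E)\}$ for every test set $E$;
\item[(3)] $\inte f(E)\ne\emptyset$ for every test set $E$ with $HD(E)>1$.
\end{enumerate}
These are countably many conditions, so $\mathcal H_\psi$ is prevalent by Lemma \ref{linear} and Theorem A. The following construction is modelled on those of \cite{M18,MR}.

\begin{proposition}\label{peak}
Let $f\in\mathcal H_\psi$, and let $Y_1\to Y_2$ be nontrivial components of a set of finite type $Y$. For every
$$q<\min\{1,d^s(Y_1,\psi)\}+\min\{1,d^u(Y_2,\psi)\}$$
there is a test set $E\subset Y_\psi$ with $HD(E)>q$ and $f(E)\subset M_f(Y_\psi)$. If $Y_1=Y_2$, we may also require $f(E)\subset L_f((Y_1)_\psi)$.
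\end{proposition}

\begin{proof}
We identify sequences with their images under $\pi_\psi$. Let $Y'\subset Y$ consist of the paths all of whose vertices can be reached from $Y_1$ and lead to $Y_2$. This set is of finite type and contains $Y_1\cup Y_2$. It equals $Y_1$ when $Y_1=Y_2$. Let $\omega^*$ be the maximum point of $f$ on $Y'$.

By Corollary \ref{residual} and Lemma \ref{test}(b), there are an $s$-separated code $W_1$ in $Y_1$ and a $u$-separated code $W_2$ in $Y_2$ whose exponents have sum greater than $q$, and such that $\omega^*\notin\overline W_1\cup\overline W_2$. By Lemma \ref{test}(a), every test set built from them has dimension greater than $q$.

Put $X=\overline W_1\cup\overline W_2$. If $Y_1=Y_2$, we enlarge $X$ as follows. Fix $w_1\in W_1$ and $w_2\in W_2$. The sequences of the form
$$\gamma=\cdots w_2w_2\,u\,w_1w_1\cdots,$$
with $u$ a finite word, are dense in the uncountable set $Y_1$. Each has countable orbit closure, so they form more than one orbit. Choose $\gamma$ whose orbit does not contain $\omega^*$, and add this orbit to $X$. In both cases $X$ is compact and does not contain $\omega^*$. So we can choose $t_0$ with
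$$\max_Xf<t_0<f(\omega^*).$$

By the definition of $Y'$, there is a sequence in $Y'$ that agrees with $\omega^*$ on a long central interval, and whose two tails are concatenations from $W_1$ and from $W_2$. Let $v$ be a sufficiently long central word of this sequence, cut between words of the codes. Then $E_0=W_1^{-\N}vW_2^{\N}$ is contained in $Y'$, and $f>t_0$ on $E_0$.

As $|j|\to\infty$, the sets $\psi^jE_0$ approach $X$ uniformly. So there is $J$ such that $f<t_0$ on $\psi^jE_0$ for $|j|>J$. Hence $m_f=\max_{|j|\le J}f\circ\psi^j$ on $E_0$. The finitely many closed sets
$$\{x\in E_0:\ m_f(x)=f(\psi^jx)\},\qquad|j|\le J,$$
cover $E_0$. One of them has nonempty interior in $E_0$, and so it contains a test set $E_1$ built from the same codes. For the corresponding $j$, put $E=\psi^jE_1$. Every $x\in E$ satisfies $f(x)=m_f(x)>t_0$, and thus $f(E)\subset M_f(Y_\psi)$.

Now suppose that $Y_1=Y_2$. Write a point $x\in E$ as $\cdots a_2a_1\,v'\,b_1b_2\cdots$, with $a_i\in W_1$ and $b_i\in W_2$. Consider the one-sided sequence obtained by concatenating the words
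$$w_1^l\,a_l\cdots a_1\,v'\,b_1\cdots b_l\,w_2^l\,u,\qquad l=l_1,\,l_1+1,\dots$$
For large $l_1$ it is the future of a point $y\in Y_1$. Every sufficiently late window of a given length in this sequence occurs in $x$, in $\gamma$, in $\overline W_1$ or in $\overline W_2$. So the forward limit set of $y$ lies in the union of $X$ and the orbit of $x$. It also contains $x$. Therefore $\ell_f(y)=f(x)$.
\end{proof}

\begin{proposition}\label{ft}
Let $\psi\in\mathcal R$ and $f\in\mathcal H_\psi$, and let $Y$ be a nonempty set of finite type. Then
$$HD(M_f(Y_\psi))=\min\{1,HD(Y_\psi)\}=\min\{1,D(Y,\psi)\}.$$
Moreover, $HD(Y_\psi)>1$ if and only if $D(Y,\psi)>1$, and in that case $M_f(Y_\psi)$ has nonempty interior. If $Y$ is a subhorseshoe, the same statements hold for $L_f(Y_\psi)$.
\end{proposition}

\begin{proof}
Both spectra of $Y_\psi$ lie in $f(Y_\psi)$, and $f$ is Lipschitz. With Lemma \ref{upper}, this gives
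$$HD(M_f(Y_\psi))\le\min\{1,HD(Y_\psi)\}\le\min\{1,D(Y,\psi)\},$$
and the same for $L_f$. If all components are trivial, then $D=0$ and we are done.

Otherwise the maximum that defines $D$ is attained at a pair $Y_1\to Y_2$ of nontrivial components. Indeed, a pair with exactly one nontrivial member $Y_i$ gives less than the pair $Y_i\to Y_i$. Put
$$D^*=\min\{1,d^s(Y_1,\psi)\}+\min\{1,d^u(Y_2,\psi)\}.$$
Both terms are positive. So $D^*=D$ if $D\le1$, and $D^*>1$ if $D>1$. Now apply Proposition \ref{peak} with $q$ close to $D^*$, and use conditions (2) and (3).
\end{proof}

\section{Dimension and interior of the spectra}

We can now prove Theorem B, with the sets $\mathcal R$ of Corollary \ref{residual} and $\mathcal H_\psi$ of Section 4.

\begin{proof}[Proof of Theorem B]
Let $s<s'<t$, and let $Y$ be given by Lemma \ref{sandwich}. Then
$$HD(\Lambda_s)\le HD(Y_\psi)\le\Delta_M(t)$$
and
$$M_f(Y_\psi)\subset M_f(\Lambda_\psi)\cap(-\infty,t),\qquad M_f(\Lambda_\psi)\cap(-\infty,s]\subset f(Y_\psi).$$
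Let $s$ increase to $t$ along a sequence. The second inclusion shows that $M_f(\Lambda_\psi)\cap(-\infty,t)$ has dimension at most $\min\{1,\Delta_M(t)\}$. The first inclusion and Proposition \ref{ft} give the opposite inequality. If $\Delta_M(t)>1$, then $HD(Y_\psi)>1$ for $s$ close to $t$, and $M_f(Y_\psi)$ contains an interval by Proposition \ref{ft}.

We turn to the Lagrange spectrum. Each component $Y_i$ of $Y$ is a subhorseshoe on which $f\le s'<t$, so $HD((Y_i)_\psi)\le\Delta_L(t)$. The last inclusion of Lemma \ref{sandwich} then gives the upper bound. Conversely, every subhorseshoe $K$ with $\max_Kf<t$ satisfies
$$L_f(K)\subset L_f(\Lambda_\psi)\cap(-\infty,t).$$
Proposition \ref{ft}, applied to these $K$, gives the lower bound. It also gives an interval when $\Delta_L(t)>1$.
\end{proof}

\begin{proof}[Proof of Corollary A]
For $t>\max f$ we have $\Delta_M(t)=\Delta_L(t)=HD(\Lambda_\psi)$.
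\end{proof}

\begin{remark}
The dynamics is perturbed only to deal with the strong bundle $F$. Suppose that $\psi$ is $C^2$ and that every ergodic measure on $\Lambda_\psi$ has a single positive and a single negative exponent. This is the case on surfaces and for conformal horseshoes.

Then $F=0$ in Step 1 of Proposition \ref{sep}. By (H1) and (i), any code in $Z$ with words of length $\ell$ satisfies $|\pi\omega-\pi\omega'|\ge ce^{-(\chi+\delta)\ell j}$ in the definition of separation. Taking the code of all loops at a vertex, with $\ell$ large, we see that $\psi$ itself has the property in Corollary \ref{residual}. So the conclusions of Theorem B hold for every such horseshoe, without perturbation.
\end{remark}

\begin{remark}
Let $\varphi$ be a transitive $C^\infty$ Anosov diffeomorphism in any dimension. Its SRB measure satisfies $h\ge\chi^u$ by the entropy formula. So Theorem \ref{katok} gives a horseshoe with $d^s+d^u>1$, both for $\varphi$ and for all $C^1$-close maps. By Proposition \ref{ft}, the spectra $L_f(M)$ and $M_f(M)$ contain intervals for $C^r$-generic $\psi$ near $\varphi$ and prevalent $f$.
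\end{remark}

\section{Phase Transition Theorem}

It remains to exclude sets of finite type whose dimension is exactly one. On surfaces this is done in \cite{LM} through the analytic dependence of the Hausdorff dimension on parameters. Here we work with the upper dimension and lower it by an explicit perturbation. Assume that $\Lambda_\psi$ has simple weak directions for all $\psi\in\mathcal U$.

\begin{proposition}\label{noncrit}
For each nonempty set of finite type $Y$, the set of $\psi\in\mathcal U$ with $D(Y,\psi)\ne1$ is open and dense.
\end{proposition}

\begin{proof}
We have
$$\chi^u(\mu)=\int\log\|D\psi|E^{wu}\|\,d\pi_*\mu,\qquad\chi^s(\mu)=-\int\log\|D\psi|E^{ws}\|\,d\pi_*\mu.$$
These numbers depend continuously on $\psi$, uniformly in $\mu$. So $D(Y,\cdot)$ is continuous, and the set in question is open. For density, it suffices to approximate a $C^\infty$ map $\psi$ with $D(Y,\psi)=1$ by maps with $D<1$.

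For $x\in\Lambda_\psi$, let $B(x)$ be the linear map that equals $I$ on the unstable space and $-I$ on the stable space. Split $\Lambda_\psi$ into finitely many relatively open and closed sets $Q$ of diameter less than $\rho$, and choose $x_Q\in Q$. There is a smooth vector field $X$, with compact support in our charts, such that
$$X(x)=B(x_Q)(x-x_Q)$$
in a neighbourhood of each $Q$. Put $\psi_s=\psi\circ(\mathrm{id}+sX)$. For fixed $\rho$, we have $\psi_s\to\psi$ in $C^\infty$ as $s\to0$.

On $\Lambda_\psi$ we have $|X|\le C\rho$. By (H3), the continuation $x^s$ of $x\in\Lambda_\psi$ satisfies $|x^s-x|\le Cs\rho$, with $C$ independent of $\rho$. If $s>0$ is small in terms of $\rho$, then $x^s$ lies in the region where $X$ is affine. Therefore
\begin{equation}\label{cocycle}
\|D\psi_s(x^s)-D\psi(x)(I+sB(x))\|\le s\,\epsilon(\rho),
\end{equation}
where $\epsilon(\rho)\to0$ as $\rho\to0$. Here we used that $\psi$ is $C^2$ and that $B$ is uniformly continuous.

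The cocycle $D\psi\,(I+sB)$ preserves the four bundles. Compared with $D\psi$, it multiplies the rate on $E^{wu}$ by $1+s$ and the rate on $E^{ws}$ by $1-s$. The bundles of a dominated splitting are obtained as fixed points of contracting graph transforms, so they are Lipschitz functions of the cocycle in the uniform norm. The same is then true of the rates on the two line bundles. By \eqref{cocycle}, for every ergodic $\mu$,
\begin{align*}
\chi^u(\mu,\psi_s)&\ge\chi^u(\mu,\psi)+\log(1+s)-Cs\,\epsilon(\rho),\\
\chi^s(\mu,\psi_s)&\ge\chi^s(\mu,\psi)-\log(1-s)-Cs\,\epsilon(\rho).
\end{align*}
Fix $\rho$ with $C\epsilon(\rho)<1/4$. For all small $s>0$, both exponents increase by at least $s/2$. The exponents are bounded above and the entropies do not change. Hence $D(Y,\psi_s)<D(Y,\psi)=1$.
\end{proof}

\begin{proof}[Proof of Theorem C]
Intersect $\mathcal R$ with the countably many open and dense sets of Proposition \ref{noncrit}. By Proposition \ref{ft}, for $\psi$ in this smaller residual set no set $Y_\psi$ of finite type has Hausdorff dimension one. The numbers $a$ and $\tilde a$ are finite because $HD(\Lambda_\psi)>1$.

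Apply Lemma \ref{sandwich} with $s=a-\delta$ and $s'=a-\delta/2$. Then
$$HD(Y_\psi)\le\Delta_M(a-\delta/4)\le1,$$
and so $HD(Y_\psi)<1$. The part of $M_f(\Lambda_\psi)$ below $a-\delta$ lies in $f(Y_\psi)$, so it has dimension less than one.

Since $\delta$ is arbitrary, $M_f(\Lambda_\psi)\cap(-\infty,a]$ has zero Lebesgue measure. On the other hand $\Delta_M(a+\delta)>1$. By Theorem B, $M_f(\Lambda_\psi)\cap(-\infty,a+\delta)$ contains an open interval, and this interval must lie in $(a,a+\delta)$.

For the Lagrange spectrum, apply Lemma \ref{sandwich} with $s=\tilde a-\delta$ and $s'=\tilde a-\delta/2$. Each of the finitely many components of $Y$ has dimension at most $\Delta_L(\tilde a-\delta/4)\le1$, and hence less than one. The part of $L_f(\Lambda_\psi)$ below $\tilde a-\delta$ lies in the union of their images under $f$. The rest of the argument is unchanged.
\end{proof}

Simple weak directions were used only in Proposition \ref{noncrit}. Theorem C would therefore extend to all horseshoes if the following statement were true.

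\begin{conj}
For any horseshoe and any nonempty set of finite type $Y$, the condition $D(Y,\psi)\ne1$ holds on a residual subset of $\mathcal U$.
\end{conj}

\begin{thebibliography}{99}

\bibitem{ARW} A. Algom, F. Rodriguez Hertz and Z. Wang, \emph{Absolutely continuous convolutions and projections of fractal measures}, arXiv:2609.36035.

\bibitem{ACW} A. Avila, S. Crovisier and A. Wilkinson, \emph{$C^1$ density of stable ergodicity}, Adv. Math. 379 (2021), 107496.

\bibitem{BDV} C. Bonatti, L. J. D\'iaz and M. Viana, \emph{Discontinuity of the Hausdorff dimension of hyperbolic sets}, C. R. Acad. Sci. Paris S\'er. I 320 (1995), 713--718.

\bibitem{CFH} Y.-L. Cao, D.-J. Feng and W. Huang, \emph{The thermodynamic formalism for sub-additive potentials}, Discrete Contin. Dyn. Syst. 20 (2008), 639--657.

\bibitem{CPZ} Y. Cao, Y. Pesin and Y. Zhao, \emph{Dimension estimates for non-conformal repellers and continuity of sub-additive topological pressure}, Geom. Funct. Anal. 29 (2019), 1325--1368.

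\bibitem{CMM} A. Cerqueira, C. Matheus and C. G. Moreira, \emph{Continuity of Hausdorff dimension across generic dynamical Lagrange and Markov spectra}, J. Mod. Dyn. 12 (2018), 151--174.

\bibitem{CWZ} Y. Cheung, Z. W. Wang and R. Zhang, \emph{Existence of a Hall ray in two-dimensional Lagrange spectra}, arXiv:2609.23464.

\bibitem{CF} T. Cusick and M. Flahive, \emph{The Markoff and Lagrange spectra}, Amer. Math. Soc., 1989.

\bibitem{E} F. Ekstr\"om, \emph{Fourier dimension of random images}, Ark. Mat. 54 (2016), 455--471.

\bibitem{FO} K. Falconer and T. O'Neil, \emph{Convolutions and the geometry of multifractal measures}, Math. Nachr. 204 (1999), 61--82.

\bibitem{HK} B. Hunt and V. Kaloshin, \emph{How projections affect the dimension spectrum of fractal measures}, Nonlinearity 10 (1997), 1031--1046.

\bibitem{HSY} B. Hunt, T. Sauer and J. Yorke, \emph{Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces}, Bull. Amer. Math. Soc. 27 (1992), 217--238.

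\bibitem{JS} X. Jin and T. Sahlsten, \emph{Absolute continuity of projections and dimension conservation for self-similar sets and measures}, arXiv:2609.29301.

\bibitem{JPS} T. Jordan, M. Pollicott and K. Simon, \emph{Hausdorff dimension for randomly perturbed self affine attractors}, Comm. Math. Phys. 270 (2007), 519--544.

\bibitem{KH} A. Katok and B. Hasselblatt, \emph{Introduction to the modern theory of dynamical systems}, Cambridge Univ. Press, 1995.

\bibitem{LM} D. Lima and C. G. Moreira, \emph{Phase transitions on the Markov and Lagrange dynamical spectra}, Ann. Inst. H. Poincar\'e C 38 (2021); arXiv:1801.04636.

\bibitem{LMV} D. Lima, C. G. Moreira and C. C. S. Villamil, \emph{Continuity of fractal dimensions in conservative generic Markov and Lagrange dynamical spectra}, arXiv preprint, 2023.

\bibitem{Mat} P. Mattila, \emph{Geometry of sets and measures in Euclidean spaces}, Cambridge Univ. Press, 1995.

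\bibitem{M11} C. G. Moreira, \emph{There are no $C^1$-stable intersections of regular Cantor sets}, Acta Math. 206 (2011), 311--323.

\bibitem{M18} C. G. Moreira, \emph{Geometric properties of the Markov and Lagrange spectra}, Ann. of Math. 188 (2018), 145--170.

\bibitem{MPV} C. G. Moreira, J. Palis and M. Viana, \emph{Homoclinic tangencies and fractal invariants in arbitrary dimension}, C. R. Acad. Sci. Paris S\'er. I 333 (2001), 475--480.

\bibitem{MR} C. G. Moreira and S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra}, Ergodic Theory Dynam. Systems 37 (2017), 1570--1591.

\bibitem{MR2} C. G. Moreira and S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra for geodesic flows on surfaces with negative curvature}, arXiv preprint, 2015.

\bibitem{MS} C. G. Moreira and W. Silva, \emph{On the geometry of horseshoes in higher dimensions}, arXiv preprint, 2012.

\bibitem{MY01} C. G. Moreira and J.-C. Yoccoz, \emph{Stable intersections of regular Cantor sets with large Hausdorff dimensions}, Ann. of Math. 154 (2001), 45--96.

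\bibitem{MY10} C. G. Moreira and J.-C. Yoccoz, \emph{Tangences homoclines stables pour des ensembles hyperboliques de grande dimension fractale}, Ann. Sci. \'Ec. Norm. Sup\'er. 43 (2010), 1--68.

\bibitem{PP} J. Parkkonen and F. Paulin, \emph{Prescribing the behaviour of geodesics in negative curvature}, Geom. Topol. 14 (2010), 277--392.

\bibitem{PS} Y. Peres and W. Schlag, \emph{Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions}, Duke Math. J. 102 (2000), 193--251.

\bibitem{Ro} S. Roma\~na, \emph{On the Lagrange and Markov dynamical spectra for Anosov flows in dimension 3}, Qual. Theory Dyn. Syst. 21 (2022).

\bibitem{SS} P. Shmerkin and V. Suomala, \emph{Spatially independent martingales, intersections, and applications}, Mem. Amer. Math. Soc. 251 (2018).

\bibitem{V} C. C. S. Villamil, \emph{On the discontinuities of Hausdorff dimension in generic dynamical Lagrange spectrum}, arXiv:2403.18940.

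\end{thebibliography}

\end{document}
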